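# The vertex number of complex projective space is exp(Θ(√n))

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a PL triangulation of $\mathbb{CP}^n$ with at most $e^{15\sqrt n}$ vertices. Earlier constructions had at least exponentially many vertices, and our bound is optimal up to the constant in the exponent. We also show that the least number of vertices of a complex homotopy equivalent to $\mathbb{HP}^n$ is $\exp(\Theta(\sqrt n))$. The same holds for the $n$-th Milnor projective space of every nontrivial compact Lie group. Finally, we show that the obstruction to smaller triangulations is local. Every triangulation of these spaces, however many vertices it has, contains a vertex of degree $\exp(\Omega(\sqrt n))$.

## 1. Introduction

How many vertices are needed to triangulate a projective space? Kühnel's minimal triangulation of $\mathbb{CP}^2$ has 9 vertices [KB]. Gorodkov [Go] proved that the 15-vertex complex of Brehm and Kühnel [BK] is a minimal triangulation of $\mathbb{HP}^2$. We study the question in all dimensions.

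For a closed smooth manifold $M$, let $\mu(M)$ be the least number of vertices of a simplicial complex PL homeomorphic to $M$. For a space $X$, let $\operatorname{ct}(X)$ be the least number of vertices of a simplicial complex homotopy equivalent to $X$. This is the covering type of Karoubi and Weibel; see [GMP]. The *degree* of a vertex is its number of neighbours. Logarithms are natural.

### Previous results

Cup products give quadratic lower bounds for all three families of projective spaces [AM, GMP].

For $\mathbb{RP}^n$, Adiprasito, Avvakumov and Karasev [AAK] found the first subexponential triangulations, and Frankl, Pach and Pálvölgyi [FPP] improved their bound. Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [F+] proved that $\mu(\mathbb{RP}^n)=\exp(\Theta(\sqrt n))$.

The same authors proved that the $k$-th Postnikov map of an $N$-vertex complex factors through a complex of dimension at most $2^{O(k^2)}\log^2N$. This gives the lower bound $\exp(\Omega(\sqrt n))$ for $\operatorname{ct}(\mathbb{CP}^n)$ and $\operatorname{ct}(\mathbb{HP}^n)$.

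Outside the real case, the upper bounds were far larger. Triangulating $\mathbb{CP}^n$ with few vertices is a long-standing problem [DS]. The bound recorded in [F+] is $\exp(O(n\log n))$, due to Datta and Spreer [DS], and a preprint of Sarkar [Sa] states the bound $O(4^n)$. I know of no earlier subexponential bound for $\mathbb{CP}^n$ or $\mathbb{HP}^n$, even up to homotopy.

### New results

**Theorem 1.** *For every $n\ge1$, the space $\mathbb{CP}^n$ with its standard PL structure has a triangulation with at most $e^{15\sqrt n}$ vertices. Consequently*
$$\mu(\mathbb{CP}^n)=\exp(\Theta(\sqrt n)).$$

For a compact Lie group $G$, let $B_nG=G^{*(n+1)}/G$ be the join of $n+1$ copies of $G$ modulo the diagonal right action. For $G=S^0,S^1,S^3$ this space is $\mathbb{RP}^n,\mathbb{CP}^n,\mathbb{HP}^n$ respectively.

**Theorem 2.** *For every nontrivial compact Lie group $G$ we have $\operatorname{ct}(B_nG)=\exp(\Theta(\sqrt n))$, with constants depending only on $G$. In particular,*
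$$\operatorname{ct}(\mathbb{HP}^n)=\exp(\Theta(\sqrt n)).$$

In both theorems the upper bound is the new part. The lower bounds follow from [F+], or from the following stronger theorem, in which the number of vertices does not appear.

**Theorem 3.** *Let $k,\Delta\ge1$, and let $K$ be a finite simplicial complex whose vertices have degree at most $\Delta$. There are a finite CW complex $Y$ with*
$$\dim Y\le\bigl(4\,(k+4)!\,\log(\Delta+2)\bigr)^2$$
*and a map $|K|\to Y$ with the following property. Every map from $|K|$ to a space whose homotopy groups vanish above degree $k$ factors through $|K|\to Y$ up to homotopy.*

**Corollary 4.** *There is an absolute constant $c>0$ with the following property. Let $M$ be a closed $d$-manifold that is a real, complex or quaternionic projective space, or is symplectic, or is aspherical, or has $p_1^{d/4}\ne0$ in rational cohomology. Then every finite complex homotopy equivalent to $M$ has a vertex of degree at least $e^{c\sqrt d}-2$.*

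Theorem 1 shows that the order $\sqrt d$ is optimal here, already for simply connected Kähler manifolds.

For $\mathbb{HP}^n$ we obtain the homotopy type only. We do not prove that $\mu(\mathbb{HP}^n)=\exp(O(\sqrt n))$.

### Method and credit

We cut projective space into regions according to the moduli of the homogeneous coordinates. Each region singles out $O(\sqrt n)$ nonzero coordinates, and regions that touch share a coordinate. We then cut each region according to the relative phases of its own coordinates only. For $\mathbb{CP}^n$, the shared coordinates force every intersection of pieces to be convex in polar coordinates. For nonabelian groups we recover convexity by passing to the convex hull of the matrices of relative phases.

The use of intersecting supports goes back to [AAK]. The recursion in Section 2 is that of the Hanner polytopes that are extremal in [FLM]. A related recursion is used for $\mathbb{RP}^n$ in [F+]. The proof of Theorem 3 uses the method of [F+], namely Morse theory for a function regularized by entropy. We make it local by truncating the entropy.

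## 2. A polytope with intersecting supports

Fix $n\ge 1$ and put $I=\{0,\dots,n\}$. Let $h$ be least with $4^h\ge n+1$, and put $m=2^h$. Then $m\le2\sqrt n$.

**Lemma 5.** *There are a set $\mathcal S$ with $|\mathcal S|\le32^m$ and, for each $s\in\mathcal S$, a number $b_s>0$ and a nonzero vector $a_s\in\mathbb Z_{\ge0}^I$ whose support $S_s$ has at most $2m$ elements, such that the following holds. The polyhedron*
$$P=\{\rho\in\mathbb R_{\ge0}^I:\langle a_s,\rho\rangle\le b_s\text{ for all }s\}$$
*is bounded. With $F_s=\{\rho\in P:\langle a_s,\rho\rangle=b_s\}$, which may be empty:*

*(a) if $\rho\in F_s$, then $\rho_i>0$ for all $i\in S_s$;*

*(b) if $F_s\cap F_{s'}\neq\emptyset$, then $S_s\cap S_{s'}\ne\emptyset$;*

*(c) at each point of $P$, the tight constraints, including those of the form $\rho_i\ge0$, have linearly independent linear parts.*

*Proof.* We define families $\mathcal A_j,\mathcal B_j$ of subsets of a $4^j$-element set. For $j=0$, both consist of the empty set and the singleton. Split a $4^{j+1}$-element set into four blocks, each carrying copies of $\mathcal A_j$ and $\mathcal B_j$.

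- A member of $\mathcal A_{j+1}$ is a union of two members of $\mathcal A_j$, taken either from blocks 1 and 2 or from blocks 3 and 4.
- A member of $\mathcal B_{j+1}$ is a union of two members of $\mathcal B_j$, one from block 1 or 2 and one from block 3 or 4.

Both families are closed under taking subsets and contain all singletons. Members of $\mathcal A_j$ and $\mathcal B_j$ have size at most $2^j$. Since $|\mathcal A_{j+1}|\le2|\mathcal A_j|^2$ and $|\mathcal B_{j+1}|\le4|\mathcal B_j|^2$, induction gives
$$2|\mathcal A_j|\le4^{2^j},\qquad 4|\mathcal B_j|\le8^{2^j}.$$
For a real vector $y$, write $y(A)=\sum_{i\in A}y_i$.

*Claim. Suppose that $y$ has a positive coordinate. If $A$ maximizes $y(\cdot)$ on $\mathcal A_j$ and $B$ maximizes it on $\mathcal B_j$, then $A\cap B\ne\emptyset$.*

This is clear for $j=0$. For the inductive step we may assume that $A$ lies in blocks 1 and 2. Its part in each of these blocks is a maximizer there. Since $y(A)>0$, one of these two blocks contains a positive coordinate. Hence the part of $B$ in blocks 1 and 2 has positive weight. That part lies in a single block and is a maximizer there. The inductive hypothesis, applied in that block, proves the claim.

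Embed $I$ in the $4^h$-element set, and let $\mathcal A,\mathcal B$ consist of the members of $\mathcal A_h,\mathcal B_h$ contained in $I$. The claim holds for these families too, as one sees by putting $y_i=-1$ outside $I$.

Let $\mathcal S=(\mathcal A\times\mathcal B)\setminus\{(\emptyset,\emptyset)\}$. For $s=(A,B)$ put $a_s=\mathbf 1_A+\mathbf 1_B$ and, provisionally, $b_s=1+|A|+|B|$. With $y_i=\rho_i-1$, the constraints become
$$y(A)+y(B)\le1.$$
The singletons show that $P$ is bounded.

If the constraint $(A,B)$ is tight at a point of $P$, then $y$ has a positive coordinate and both $A$ and $B$ are maximizers. The families are closed under subsets, so $y_i\ge0$ on $A\cup B$. This gives (a). If $(A',B')$ is tight at the same point, the claim gives $A\cap B'\neq\emptyset$. This gives (b).

By compactness, (a) and (b) survive any sufficiently small change of the $b_s$. Make such a change so that the $b_s$ become linearly independent over $\mathbb Q$. A dependence among the linear parts of tight constraints can be chosen rational. Evaluating it at the point gives a rational relation among the $b_s$. So the dependence involves only the coordinate functionals, which is impossible. This proves (c). ∎

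Put $\Sigma=\bigcup_sF_s$. Each ray from the origin in $\mathbb R^I_{\ge0}$ meets $\Sigma$ exactly once.

For each $s$, choose $i_s\in S_s$ and put $J_s=S_s\setminus\{i_s\}$. For nonempty $\tau\subset\mathcal S$, put
$$F_\tau=\bigcap_{s\in\tau}F_s,\qquad S_\tau=\bigcup_{s\in\tau}S_s.$$
Let $\Gamma_\tau$ be the graph on $S_\tau$ with edges $\{i_s,j\}$ for $s\in\tau$ and $j\in J_s$. Choose a *root* $o=i_{s_0}$ with $s_0\in\tau$. Property (b) gives the following.

**(d)** *If $F_\tau\ne\emptyset$, then each $i_s$ with $s\in\tau$ is within distance 2 of $o$ in $\Gamma_\tau$, and every vertex is within distance 3 of $o$.*

## 3. The triangulation of $\mathbb{CP}^n$

Represent points of $\mathbb{CP}^n$ by vectors $z\in\mathbb C^I$ with $\rho=(|z_i|)_{i\in I}\in\Sigma$, modulo unit scalars. When $z_i\ne0$, write $z_i=\rho_ie^{2\pi\sqrt{-1}\,\theta_i}$ with $\theta_i\in\mathbb R/\mathbb Z$. Put
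$$\varphi_s(\theta)=(\theta_j-\theta_{i_s})_{j\in J_s}.$$
By (a), this is a well-defined point of $(\mathbb R/\mathbb Z)^{J_s}$ whenever $\rho\in F_s$. We use the same formula for real vectors $\theta$.

### 3.1. The pieces

Let $L_s=\frac17\mathbb Z^{J_s}$ and $\Lambda_s=L_s/\mathbb Z^{J_s}$. A *label* is a pair $(s,c)$ with $s\in\mathcal S$ and $c\in\Lambda_s$. Choose real weights $w_{s,c}$ with $|w_{s,c}|<10^{-3}$, such that all the weights together with $1$ are linearly independent over $\mathbb Q$.

For $\tilde c\in L_s$ with class $c\in\Lambda_s$, define the tile
$$R_s(\tilde c)=\{x\in\mathbb R^{J_s}:\ \|x-\tilde c\|^2+w_{s,c}\le\|x-\tilde c'\|^2+w_{s,c'}\ \text{ for all }\tilde c'\in L_s\setminus\{\tilde c\}\}.\tag{1}$$
The inequalities are affine in $x$. The tiles cover $\mathbb R^{J_s}$ and are permuted by integer translations. Comparing $\tilde c$ with $\tilde c\pm\frac17e_j$ gives
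$$|x_j-\tilde c_j|\le\tfrac1{14}+\tfrac7{1000}<\tfrac1{12}\qquad\text{for }x\in R_s(\tilde c).\tag{2}$$
So only finitely many of the inequalities matter, and each tile is a convex polytope.

For a label $(s,c)$, let $X_{s,c}\subset\mathbb{CP}^n$ be the set of points for which $\rho\in F_s$ and $\varphi_s(\theta)$ lies in the image of $R_s(\tilde c)$ in the torus. These sets cover $\mathbb{CP}^n$.

Let $K$ be the nerve of this cover. Its simplices are the nonempty sets $\sigma$ of labels for which $X_\sigma=\bigcap_{(s,c)\in\sigma}X_{s,c}$ is nonempty. The number of vertices of $K$ is at most
$$32^m\cdot7^{2m}=1568^m\le e^{15\sqrt n}.$$
We show that $K$ triangulates $\mathbb{CP}^n$.

### 3.2. Every intersection is a convex cell

We use an elementary fact.

**(∗)** Suppose a nonempty polytope is given by affine equations and inequalities, and at each of its points the equations and tight inequalities have independent linear parts. Then its codimension is the number of equations, and its relative interior is the set where all the inequalities are strict.

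Indeed, by independence one can move from any point so as to preserve the equations and make all tight inequalities strict.

**Proposition 6.** *For each $\sigma\in K$, polar coordinates give a homeomorphism from a compact convex set of dimension $2n+1-|\sigma|$ onto $X_\sigma$. It takes the relative boundary onto $\bigcup_{\sigma'\supsetneq\sigma}X_{\sigma'}$.*

*Proof.* Let $\tau$ be the set of those $s$ that occur in labels of $\sigma$. Put $S=S_\tau$ and let $o$ be the root. By (a), the coordinates $z_i$ with $i\in S$ do not vanish on $X_\sigma$. Normalize so that $\theta_o=0$. Then $X_\sigma$ is identified with $B\times\Theta$, where
$$B=\bigl\{\bigl((\rho_i)_{i\in S},(z_j)_{j\notin S}\bigr):\ \bigl((\rho_i)_{i\in S},(|z_j|)_{j\notin S}\bigr)\in F_\tau\bigr\},$$
and $\Theta$ is the set of $\theta\in(\mathbb R/\mathbb Z)^S$ with $\theta_o=0$ that satisfy the tile conditions of $\sigma$.

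*Step 1: the factor $B$.* The equations $\langle a_s,\rho\rangle=b_s$ for $s\in\tau$ involve only the $\rho_i$ with $i\in S$. They are independent by (c). The constraints $\rho_i\ge0$ for $i\in S$ are never tight, by (a). The other constraints are
$$\sum_{i\in S}a_{s,i}\rho_i+\sum_{j\notin S}a_{s,j}|z_j|\le b_s\qquad(s\notin\tau).$$
Their left sides are convex because $a_s\ge0$. By (c) and (∗), they are all strict at some point of $B$. Hence $B$ is compact and convex, with
$$\dim B=|S|+2(n+1-|S|)-|\tau|.$$
A convex function that attains its maximum at a relative interior point is constant. So the relative interior of $B$ consists exactly of the points with $\rho\notin F_s$ for all $s\notin\tau$.

*Step 2: $\Theta$ lifts to a single convex polytope.* Lift one point of $\Theta$ to $\theta^*\in\mathbb R^S$ with $\theta^*_o=0$. For each $(s,c)\in\sigma$, choose the lift $\tilde c$ with $\varphi_s(\theta^*)\in R_s(\tilde c)$. Put
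$$Q=\{\theta\in\mathbb R^S:\ \theta_o=0,\ \ \varphi_s(\theta)\in R_s(\tilde c)\text{ for all }(s,c)\in\sigma\}.$$
We claim that reduction modulo $\mathbb Z^S$ is a bijection $Q\to\Theta$.

If $\theta\in Q$, then by (2) the vector $\theta-\theta^*$ changes by less than $1/6$ along each edge of $\Gamma_\tau$. By (d), all its coordinates have absolute value less than $1/2$. Thus $Q$ is bounded and $Q\to\Theta$ is injective.

Now take any point of $\Theta$. Its difference from $\theta^*$ changes by less than $1/6$, measured in $\mathbb R/\mathbb Z$, along each edge. By (d), this difference has a real lift $\delta$ with
$$\delta_o=0,\qquad|\delta_{i_s}|<\tfrac26\ \ (s\in\tau),\qquad|\delta_j|<\tfrac36\ \ (j\in S).$$
For each $(s,c)\in\sigma$ there is an integer vector $u$ with $\varphi_s(\theta^*+\delta)\in R_s(\tilde c)+u$. By (2),
$$|\delta_j-\delta_{i_s}-u_j|<\tfrac16\qquad(j\in J_s).$$
Therefore $|u_j|<\frac36+\frac26+\frac16=1$, so $u=0$. Thus $\theta^*+\delta\in Q$, which proves surjectivity.

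*Step 3: the dimension and boundary of $Q$.* For each $s\in\tau$, single out one label $(s,c_s)\in\sigma$. Inside $\{\theta_o=0\}$, the polytope $Q$ is given by the constraints (1) for the tiles $R_s(\tilde c_s)$, applied to $\varphi_s(\theta)$. The constraints belonging to the chosen lifts of the other labels of $\sigma$ are imposed as equations. There are $|\sigma|-|\tau|$ such equations.

At a point $\theta\in Q$, the constraint belonging to $\tilde c'\in L_s$ is tight exactly when $\varphi_s(\theta)\in R_s(\tilde c')$. By (2), these $\tilde c'$ and $\tilde c_s$ have pairwise distinct classes in $\Lambda_s$. Each tight constraint has the form
$$(\text{rational linear form in }\theta)=(\text{rational number})+w_{s,c'}-w_{s,c_s}.$$
A dependence among these linear forms could be chosen rational. Each $w_{s,c'}$ occurs in only one tight constraint, so we would obtain a nontrivial rational relation among $1$ and the weights. Hence the forms are independent, and (∗) gives
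$$\dim Q=|S|-1-(|\sigma|-|\tau|).$$
It also shows that the relative interior of $Q$ consists exactly of the points that satisfy no tile condition $(s,c)\notin\sigma$ with $s\in\tau$.

Combining the three steps, $X_\sigma\cong B\times Q$ has dimension $2n+1-|\sigma|$. A point lies in its relative interior if and only if it lies in no piece $X_{s,c}$ with $(s,c)\notin\sigma$. ∎

### 3.3. The nerve is PL homeomorphic to $\mathbb{CP}^n$

For $\sigma\in K$, let $D(\sigma)$ be its dual cone. This is the subcomplex of the barycentric subdivision spanned by the barycentres of the simplices containing $\sigma$. It is a cone over
$$\partial D(\sigma)=\bigcup_{\sigma'\supsetneq\sigma}D(\sigma').$$
The sets $D(\sigma)\setminus\partial D(\sigma)$ partition $|K|$. By Proposition 6, the interiors of the cells $X_\sigma$ partition $\mathbb{CP}^n$.

We construct compatible homeomorphisms $D(\sigma)\to X_\sigma$ by descending induction on $|\sigma|$. If $\sigma$ is maximal, then $X_\sigma$ has empty boundary, so both spaces are points. Otherwise the maps already constructed give a homeomorphism $\partial D(\sigma)\to\partial X_\sigma$. Extend it by coning from a relative interior point of the convex set $B\times Q$. Together these maps give a homeomorphism $|K|\to\mathbb{CP}^n$.

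This homeomorphism is built in finitely many steps from semialgebraic maps and from sine and cosine on bounded intervals. It is therefore subanalytic.

The standard PL structure of $\mathbb{CP}^n$ also has a subanalytic representative. To obtain one, embed $\mathbb{CP}^n$ analytically in Euclidean space and take a fine secant approximation to a smooth triangulation. Composing with the analytic nearest-point retraction gives again a smooth triangulation [Mu, §§8–10], and this one is subanalytic.

Shiota and Yokoi [SY] proved that subanalytically homeomorphic compact polyhedra are PL homeomorphic. Hence $K$ is PL homeomorphic to the standard $\mathbb{CP}^n$. This proves the upper bound in Theorem 1. ∎

## 4. Quaternionic projective space and other compact groups

For nonabelian $G$, relative phases do not depend linearly on the coordinates, so Step 2 above is not available. We enlarge the space of phases instead.

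Embed $G$ in some $O(r)$. Then $G$ is a compact real algebraic submanifold of the space of $r\times r$ matrices, on which we use the Frobenius inner product. In this section, implied constants depend only on this embedding.

For $c\in G$, define the affine function
$$d_c(x)=2r-2\langle x,c\rangle.$$
For a random element $\gamma$ of $G$ we have
$$d_c(\mathbb E\gamma)=\mathbb E\|\gamma-c\|^2.\tag{3}$$
Fix a small $\varepsilon\in(0,1)$ and a finite set $C\subset G$ such that every point of $G$ is within distance $\varepsilon$ of $C$.

For nonempty $S\subset I$, embed $G_S=G^S/G$ in a vector space by $g\mapsto(g_ig_j^{-1})_{i,j\in S}$. Let $E_S$ be its convex hull. For $\tau$ with $F_\tau\neq\emptyset$ and for $S\supset S_\tau$, define
$$Z_\tau^S=\Bigl\{M\in E_S:\ \min_{c\in C}d_c(M_{j,i_s})\le\varepsilon\ \text{ for all }s\in\tau,\ j\in J_s\Bigr\}.$$
This set contains $G_S$, because $\varepsilon^2\le\varepsilon$.

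**Lemma 7.** *If $\varepsilon$ is small enough, independently of $n$ and $\tau$, then $G_{S_\tau}$ is a strong deformation retract of $Z_\tau^{S_\tau}$.*

*Proof.* Let $M\in Z_\tau^{S_\tau}$. Write $M_{ij}=\mathbb E(\gamma_i\gamma_j^{-1})$ for a random $\gamma\in G^{S_\tau}$, normalized so that $\gamma_o=1$.

By (3), along each edge $\{i,j\}$ of $\Gamma_\tau$ the element $\gamma_j\gamma_i^{-1}$ is within $L^2$-distance $\sqrt\varepsilon$ of a constant element of $G$. The metric is bi-invariant. So by (d), each $\gamma_i$ is within $L^2$-distance $3\sqrt\varepsilon$ of a constant $k_i\in G$.

Since $G$ is a compact submanifold, the component of $\gamma_i-k_i$ normal to $G$ at $k_i$ has norm $O(\|\gamma_i-k_i\|^2)$. Hence
$$M_{io}=\mathbb E\gamma_i=k_i+v_i+O(\varepsilon),$$
where $v_i$ is tangent to $G$ at $k_i$ and $\|v_i\|\le3\sqrt\varepsilon$. The point $k_i+v_i$ is within $O(\|v_i\|^2)$ of $G$. So $M_{io}$ is within $O(\varepsilon)$ of $G$.

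For small $\varepsilon$, the matrix $M_{io}$ therefore has a unique nearest point $g_i\in G$, which depends continuously on $M$. The map $\pi(M)=(g_ig_j^{-1})_{i,j}$ is a retraction onto $G_{S_\tau}$.

By Cauchy–Schwarz,
$$\|M_{ij}-M_{io}M_{jo}^{T}\|=\bigl\|\mathbb E\bigl[(\gamma_i-\mathbb E\gamma_i)(\gamma_j-\mathbb E\gamma_j)^T\bigr]\bigr\|\le9\varepsilon.$$
It follows that
$$\|M_{ij}-\pi(M)_{ij}\|=O(\varepsilon)\qquad\text{for all }i,j.\tag{4}$$

Fix $s\in\tau$ and $j\in J_s$, and put $x=M_{j,i_s}$ and $y=\pi(M)_{j,i_s}\in G$. Choose $c\in C$ minimizing $d_c(x)$, so that $d_c(x)\le\varepsilon$. All points of $C$ have the same norm, so $c$ is also a nearest point of $C$ to $x$. By (4) and the choice of $C$, we have $\|x-c\|=O(\varepsilon)$. Hence, for small $\varepsilon$,
$$d_c(y)=\|y-c\|^2=O(\varepsilon^2)\le\varepsilon.$$
As $d_c$ is affine, $d_c\le\varepsilon$ on the whole segment from $x$ to $y$. So the straight-line homotopy from $M$ to $\pi(M)$ stays in $Z_\tau^{S_\tau}$. ∎

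*Proof of the upper bound in Theorem 2.* Fix $\varepsilon$ as in Lemma 7, and discard those $s$ with $F_s=\emptyset$. Write points of $B_nG$ as $[\rho_0g_0,\dots,\rho_ng_n]$ with $\rho\in\Sigma$, where $g_i$ is forgotten when $\rho_i=0$. Put
$$U_s=\{\rho\in F_s\}\subset B_nG,\qquad W_s=F_s\times Z^I_{\{s\}},\qquad W=\bigcup_sW_s\subset\mathbb R^I\times E_I.$$
The intersections $U_\tau=\bigcap_{s\in\tau}U_s$ and $W_\tau=\bigcap_{s\in\tau}W_s=F_\tau\times Z^I_\tau$ are nonempty exactly when $F_\tau$ is. For such $\tau$, consider the maps
$$U_\tau\longrightarrow G_{S_\tau}\hookrightarrow Z_\tau^{S_\tau}\longleftarrow W_\tau.\tag{5}$$
The outer maps forget $\rho$ and all indices outside $S_\tau$. The first is well defined by (a). All three maps are natural in $\tau$. Each is a homotopy equivalence, for the following reasons.

- Scaling the coordinates $\rho_j$ with $j\notin S_\tau$ down to zero preserves $F_\tau$. This deformation retracts $U_\tau$ onto the product of $G_{S_\tau}$ with a nonempty convex set.
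- The middle map is an equivalence by Lemma 7.
- The set $F_\tau$ is convex. The restriction $E_I\to E_{S_\tau}$ has a linear section, induced by putting $g_j=g_o$ for $j\notin S_\tau$. Its fibres are convex, and $Z_\tau^I$ is the full preimage of $Z_\tau^{S_\tau}$. So $Z^I_\tau$ deformation retracts along the fibres onto a copy of $Z_\tau^{S_\tau}$.

Both covers consist of compact semialgebraic sets. For $B_nG$ this uses the embedding given by the matrices $\rho_i\rho_jg_ig_j^{-1}$. So both are covers by subcomplexes of suitable triangulations.

A complex covered by finitely many subcomplexes is homotopy equivalent to the homotopy colimit of their nonempty intersections. Objectwise homotopy equivalences of diagrams induce equivalences of homotopy colimits [Ha, §4.G]. Thus (5) gives $B_nG\simeq W$.

Finally, $W$ is the union of the compact convex sets
$$F_s\times\{M\in E_I:\ d_{c_j}(M_{j,i_s})\le\varepsilon\text{ for all }j\in J_s\},\qquad s\in\mathcal S,\quad (c_j)\in C^{J_s}.$$
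By the nerve theorem, $W$ is homotopy equivalent to their nerve. This nerve has at most $(32|C|^2)^m=\exp(O(\sqrt n))$ vertices. ∎

## 5. The local lower bound

Let $K$ be as in Theorem 3, with vertex set $V$, and put $q=k+2\ge3$. Let $\Omega$ be the simplex of probability vectors on $V$, so that $|K|\subset\Omega$. For $t\in\Omega$, let $X_1,\dots,X_q$ be independent random vertices with law $t$, and put
$$F(t)=\Pr\bigl[\{X_1,\dots,X_q\}\notin K\bigr].$$
This polynomial vanishes on $|K|$.

### 5.1. Extending maps

**Lemma 8.** *Let $Z$ be compact with $|K|\subset Z\subset\{F<1/q!\}$. Let $T$ be a space whose homotopy groups vanish above degree $k$. Then every map $f:|K|\to T$ extends to $Z$ up to homotopy.*

*Proof.* For $0\le j\le q$, put
$$p_{v_1\dots v_j}(t)=\Pr\bigl[\{v_1,\dots,v_j,X_{j+1},\dots,X_q\}\notin K\bigr].$$
For $j=0$ this is $F$. For $j<q$,
$$\sum_vt_v\,p_{v_1\dots v_jv}(t)=p_{v_1\dots v_j}(t).\tag{6}$$

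Choose a subcomplex $Q$ of an iterated barycentric subdivision of $\Omega$ with $Z\subset Q\subset\{F<1/q!\}$. Put $\varepsilon=\max_QF$, and choose $\delta>0$ with $\varepsilon+q\delta<1/q!$. Subdivide further, so that every $p_{v_1\dots v_j}$ varies by at most $\delta$ on every simplex. Write $t_\alpha$ for the barycentre of a simplex $\alpha$ of $Q$.

We assign to each $j$-simplex $\alpha$ with $j\le k+1$ a vertex $\psi(\alpha)\in\operatorname{supp}t_\alpha$. Let $\Phi_\alpha(t)$ be the average of $p_{\psi(\alpha_0)\dots\psi(\alpha_j)}(t)$ over the $(j+1)!$ complete flags $\alpha_0\subset\dots\subset\alpha_j=\alpha$. We arrange, by induction on $j$, that
$$\Phi_\alpha(t_\alpha)\le\varepsilon+j\delta.\tag{7}$$

Draw $\psi(\alpha)$ at random with law $t_\alpha$. If $j=0$, then by (6) the expectation of $\Phi_\alpha(t_\alpha)$ is $F(t_\alpha)\le\varepsilon$. If $j>0$, it is the average of $\Phi_\beta(t_\alpha)$ over the facets $\beta$ of $\alpha$. This is at most $\varepsilon+(j-1)\delta+\delta$. So some choice satisfies (7).

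If the vertices assigned to a complete flag of $\alpha$ did not form a simplex of $K$, the corresponding term would equal $1$. Then $\Phi_\alpha\ge1/q!$, contradicting (7). So $\psi$ is a simplicial map from the barycentric subdivision of the skeleton $Q^{(k+1)}$ to $K$.

If $\alpha$ lies in a simplex of $K$, then $\psi$ maps $\alpha$ into that simplex. Hence the restriction of $\psi$ to $|K|\cap Q^{(k+1)}$ is linearly homotopic to the inclusion into $|K|$.

Since $\pi_i(T)=0$ for $i>k$, the map $f\psi$ extends over $Q$. For the same reason, the homotopy between $f\psi$ and $f$ extends over $|K|$. ∎

### 5.2. A Morse function with small indices

Put
$$a=\frac1{\Delta+1},\qquad L=\log(\Delta+2)>1,\qquad\lambda=2\,q!\,L.$$
Define the truncated entropy
$$H(t)=\sum_v\chi(t_v),\qquad \chi(x)=x\log\frac{1+a}{x+a}.$$
For $0\le x\le1$ we have $0\le \chi(x)\le Lx$ and
$$\chi''(x)=-\frac1{x+a}-\frac a{(x+a)^2}\le-\frac1{x+a}.$$
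In particular $0\le H\le L$, however large $V$ is.

Let $\Psi_0=\lambda F-H$ and $Z=\{\Psi_0\le1\}$. We have $\Psi_0\le0$ on $|K|$. On $Z$ we have $F\le(L+1)/\lambda<1/q!$. So Lemma 8 applies to $Z$.

**Lemma 9.** *At every point of $\Omega$, the Hessian of $\Psi_0$ has at most $4\lambda^2q^2(q-1)^2$ negative eigenvalues.*

*Proof.* On $\Omega$, the function $1-F$ is the sum of the monomials $t_{v_1}\cdots t_{v_q}$ over all ordered tuples whose underlying set is in $K$. The second partial derivatives of this polynomial are $q(q-1)g_{vw}$, where
$$g_{vw}=\Pr\bigl[\{v,w,X_3,\dots,X_q\}\in K\bigr].$$
Write a tangent vector as $\xi_v=\sqrt{t_v+a}\,\zeta_v$, and put $A_{vw}=\sqrt{t_v+a}\;g_{vw}\sqrt{t_w+a}$. Then
$$\operatorname{Hess}\Psi_0(\xi,\xi)\ge\|\zeta\|^2-\lambda q(q-1)\,\zeta^TA\zeta.\tag{8}$$

Let $N[u]$ consist of the vertex $u$ and its neighbours, so that $a\,|N[u]|\le1$. We have $g_{vw}^2\le g_{vw}\le\Pr\bigl[v,w\in N[X_3]\bigr]$. Therefore
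$$\operatorname{tr}A^2=\sum_{v,w}(t_v+a)(t_w+a)g_{vw}^2\le\mathbb E\Bigl[\Bigl(\sum_{v\in N[X_3]}(t_v+a)\Bigr)^2\Bigr]\le4.$$
So at most $4\lambda^2q^2(q-1)^2$ eigenvalues of the symmetric matrix $A$ exceed $1/(\lambda q(q-1))$. The lemma follows from (8). ∎

*Proof of Theorem 3.* Push $|K|$ slightly towards the barycentre of $\Omega$. This gives a map $\iota:|K|\to\operatorname{int}\Omega$ that is homotopic to the inclusion within $\{\Psi_0<1/4\}$.

Choose $\eta>0$ so small that $-\eta\sum_v\log t_v<1/4$ on the image of $\iota$. By Sard's theorem there is a linear function $\ell$, with $|\ell|<1/8$ on $\Omega$, such that
$$\Psi=\Psi_0-\eta\sum_v\log t_v+\ell$$
is a Morse function on $\operatorname{int}\Omega$. Its sublevel sets are compact. Choose a regular value $b\in(5/8,7/8)$ and put $Y'=\{\Psi\le b\}$. Then
$$\iota(|K|)\subset Y'\subset Z.$$

The function $\Psi-\Psi_0$ is convex. By Lemma 9, every critical point of $\Psi$ therefore has index at most
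$$4\lambda^2q^2(q-1)^2=\bigl(4q(q-1)\,q!\,L\bigr)^2\le\bigl(4(k+4)!\,L\bigr)^2.$$
By Morse theory, $Y'$ is homotopy equivalent to a finite CW complex $Y$ of at most this dimension.

Given $f:|K|\to T$, let $\bar f:Z\to T$ be the map from Lemma 8. Since $\iota$ is homotopic to the inclusion within $Z$, we have $f\simeq(\bar f|_{Y'})\circ\iota$. This is the required factorization. ∎

### 5.3. Consequences

Suppose that a product of cohomology classes of $K$, each of degree between $1$ and $k$, is nonzero in degree $d$. These classes define a map to a product of Eilenberg–Mac Lane spaces. By Theorem 3 they are pulled back from $Y$, so $\dim Y\ge d$. Hence
$$\Delta+2\ge\exp\Bigl(\frac{\sqrt d}{4(k+4)!}\Bigr).\tag{9}$$

*Proof of Corollary 4.* For projective spaces, symplectic manifolds and manifolds with $p_1^{d/4}\neq0$, apply (9) with $k=4$. The class is, respectively, the mod 2 generator, the symplectic class and $p_1$.

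If $M$ is aspherical, apply Theorem 3 with $k=1$ to a homotopy equivalence $|K|\to M$. Since $H_d(M;\mathbb F_2)\ne0$, we again have $\dim Y\ge d$. ∎

*The lower bounds in Theorems 1 and 2.* The number of vertices of a complex exceeds its maximum degree. So Corollary 4 gives the lower bounds for $\mathbb{CP}^n$ and $\mathbb{HP}^n$.

In general, a nontrivial compact Lie group $G$ contains a subgroup of some prime order $p$. A faithful complex representation of $G$ restricts to this subgroup as a sum of characters, of which some number $j\ge1$ are nontrivial. Its Chern class $c_j\in H^{2j}(BG;\mathbb F_p)$ restricts to a non-nilpotent class on $B(\mathbb Z/p)$, so $c_j$ is not nilpotent.

The join $G^{*(n+1)}$ is $(n-1)$-connected, so $H^i(BG;\mathbb F_p)\to H^i(B_nG;\mathbb F_p)$ is injective for $i\le n$. Hence $c_j^{\lfloor n/2j\rfloor}$ is nonzero on $B_nG$. Now (9) with $k=2j$ gives $\operatorname{ct}(B_nG)\ge\exp(\Omega(\sqrt n))$. This completes the proofs of Theorems 1 and 2. ∎
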